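\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Main Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}

\title{Shellable spheres of superlinear diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct shellable simplicial spheres with $n$ vertices whose dual graphs have diameter $\Omega(n\log n)$. Hence the linear Hirsch conjecture is false for spheres, even for shellable ones. The construction cuts the boundaries of cyclic polytopes into shellable sectors, and glues their joins along a fixed $3$-dimensional pattern.
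\end{abstract}
\maketitle

\section{Introduction}

Vertex-decomposable spheres are shellable, and shellable spheres are constructible. Benedetti and Menara~\cite{BM} recently separated the last two classes. Much of the interest in this hierarchy comes from the \emph{diameter} of a sphere, that is, the diameter of the graph in which two facets are adjacent if they share a ridge. Provan and Billera~\cite{PB} introduced vertex-decomposability because it forces a $d$-sphere with $n$ vertices to satisfy the Hirsch bound $n-d-1$. The bound fails for some spheres~\cite{MW}, and even for some polytopes~\cite{Sa}, but only by a small factor. The best lower bound for spheres that we know of is about $1.11\,(n-d)$, due to Criado and Santos~\cite{CS}. The general upper bounds are quasi-polynomial~\cite{KK}, or exponential in $d$~\cite{La}. This leaves room for the \emph{linear Hirsch conjecture}, which asserts that the diameter is at most $Cn$ for an absolute constant $C$; see the survey~\cite{Sa2}.

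In this paper we disprove this statement for spheres, and we show that it fails already for shellable ones. Our tool is a decomposition of the boundary $Z_\ell$ of the cyclic $2\ell$-polytope as an open book with binding $Z_{\ell-1}$.

\begin{main}[Theorem~\ref{thm:book}]\label{thm:A}
Let $Z_\ell$ have $rm$ vertices, where $r\ge5$ and $m\ge\ell\ge1$. Then $Z_\ell$ is the union of a cyclic sequence of $r$ shellable balls, each of which takes at least $m/\ell$ steps to cross. Any two consecutive ones meet in a shellable ball with boundary $Z_{\ell-1}$.
\end{main}

The spheres $Z_1\subset Z_2\subset\cdots\subset Z_K$ all have the same vertices. We will force every path between two given facets to travel a fixed fraction of the way around each of them. The cost of doing so is a harmonic sum $h_K=1+\frac12+\dots+\frac1K$, which is unbounded. This gives our main result.

\begin{main}[Theorem~\ref{thm:sphere}]\label{thm:B}
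For every $K\ge1$ there is a shellable simplicial sphere of dimension $K^2+K+1$, with $n=47K^2+4$ vertices, whose diameter is at least $5K^2h_K$. For large $K$ this exceeds $\frac1{20}\,n\ln n$.
\end{main}

In a fixed dimension the diameter is linear in $n$, by Larman's bound. We show that the constant has to grow with the dimension.

\begin{main}[Section~\ref{sec:C}]\label{thm:C}
For every $d\ge3$ and all sufficiently large $n$ there is a shellable $d$-sphere with $n$ vertices and diameter at least $\frac14\,n\ln d$.
\end{main}

We do not claim that our spheres are polytopal. The linear Hirsch conjecture for polytopes, and the polynomial one for spheres, are not decided here.

The closest earlier construction is that of Eisenbrand, H\"ahnle, Razborov and Rothvo\ss~\cite{EHRR}. They obtained almost quadratic length for \emph{connected layer families}, which are set systems subject only to a connectivity condition. We borrow their idea of moving elements one at a time between two groups of symbols, while combining a design on one group with a design on the other. Three further ingredients have precedents. Faces were sorted by the sums of their vertices in~\cite{LMR}. Nevo, Santos and Wilson~\cite{NSW} retriangulated staircases in a join of two paths, and a diagonal pattern on a torus in $S^3$ underlies Santos' counterexample~\cite{Sa}. Finally, the double count in Lemma~\ref{lem:thin} is a variant of an argument of Kalai~\cite{Ka}.

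\section{Known facts about shellings}\label{sec:facts}

All complexes are finite and simplicial, and $\varnothing$ counts as a face. Let $Y$ be a subcomplex of $X$; we allow $Y$ to have no faces at all. A \emph{shelling of the pair $(X,Y)$} is an order $F_1,\dots,F_N$ of the maximal faces of $X\setminus Y$, all of the same size, with the following property. For each $i$ there is a \emph{restriction face} $R_i\subseteq F_i$ such that a subset of $F_i$ lies neither in $Y$ nor in an earlier $F_j$ if and only if it contains $R_i$. When $Y$ has no faces, this is the usual notion of a shelling of $X$. Shellings of $(X',X)$ and $(X'',X')$ of the same dimension can be concatenated.

The \emph{dual complex} of a simple polytope consists of the sets of facets that have a common point. Its facets correspond to the vertices of the polytope.

\begin{proposition}\label{prop:facts}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},nosep]
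\item \textup{(Bruggesser--Mani~\cite{BrM})} Ordering the vertices of a simple polytope by a generic linear functional gives a shelling of its dual complex.
\item \textup{(Danaraj--Klee~\cite{DK})} A shellable complex in which every ridge lies in at most two facets is a PL ball or a PL sphere. It is a sphere if and only if every ridge lies in two facets.
\item The reverse of a shelling of a ball $B$ is a shelling of $(B,\partial B)$.
\item If $(X,Y)$ and $(X',Y')$ are shellable pairs on disjoint vertex sets, then the pair $(X*X',\,X*Y'\cup Y*X')$ is shellable.
\end{enumerate}
\end{proposition}
\begin{proof}
Parts (c) and (d) are standard; we recall the arguments.

(c) Let $B_i$ be the ball formed by the first $i$ facets, and let $\sigma\subseteq F_i$. Then $\sigma$ lies neither in $\partial B$ nor in a later facet if and only if it is interior to $B_i$. If $\sigma$ misses some $v\in F_i\setminus R_i$, then it lies in the boundary ridge $F_i-v$ of $B_i$. If $\sigma\supseteq F_i\setminus R_i$, then the last facet of the link of $\sigma$ in $B_i$ is attached along its whole boundary, so this link is a sphere. Thus the reverse order has restriction faces $F_i\setminus R_i$.

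(d) Order the faces $F_i\cup F'_j$ lexicographically. The restriction faces are $R_i\cup R'_j$.
\end{proof}

We also use that every triangulated $2$-dimensional disk is shellable. For this fact, and for cyclic polytopes, see~\cite{Zi}.

\section{Proof of Main Theorem A}\label{sec:A}

Fix $\ell\ge1$ and $M\ge5\ell$. A \emph{domino} is a subset $\{x,x+1\}$ of $\Z/M\Z$, with left vertex $x$ and right vertex $x+1$. Let $Z_\ell$ be the complex whose facets are the unions of $\ell$ disjoint dominoes, and put $Z_0=\{\varnothing\}$. By Gale's evenness condition, $Z_\ell$ is the boundary of the cyclic $2\ell$-polytope. The \emph{level} of the facet $F=\bigcup_i\{x_i,x_i+1\}$ is
\[
\theta(F)=x_1+\dots+x_\ell\ \in\ \Z/M\Z .
\]
A \emph{run} of a face is a maximal set of consecutive vertices in it. Delete from $F$ the right vertex of a domino. The other facet containing this ridge is obtained by shifting that domino, and all dominoes before it in its run, one step to the left. Deleting a left vertex has the mirror effect. In particular,
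\begin{equation}\label{eq:step}
\text{the levels of adjacent facets differ by at least $1$ and at most $\ell$.}
\end{equation}

\begin{definition}
A ridge \emph{crosses $k$} if its two facets have levels $k-i$ and $k+j$, with $i\ge1$, $j\ge0$ and $i+j\le\ell$. The \emph{page} $P_k$ is the complex generated by the ridges that cross $k$. For $\ell\le k'-k\le M-\ell$, the \emph{sector} $Q[k,k')$ is the complex generated by the facets of levels $k,\dots,k'-1$.
\end{definition}

By~\eqref{eq:step}, the ridges that lie in exactly one facet of $Q[k,k')$ are the facets of $P_k$ and of $P_{k'}$.

\begin{lemma}\label{lem:pages}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item Every page contains $Z_{\ell-1}$. Every set of at most $\ell-1$ vertices is a face of $Z_{\ell-1}$.
\item If $\sigma\in Z_\ell\setminus Z_{\ell-1}$, then the levels of the facets containing $\sigma$ lie among $\ell+1$ consecutive residues. Hence $P_k\cap P_{k'}=Z_{\ell-1}$ whenever $k$ and $k'$ have cyclic distance at least $\ell$.
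\item Every page is a shellable ball with boundary $Z_{\ell-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\sigma$ be a facet of $Z_{\ell-1}$. If $y,y'$ are cyclically consecutive in the complement of $\sigma$, then $\sigma\cup\{y,y'\}$ is a facet of $Z_\ell$. These facets form a closed path in which every step is a shift to the right. So for each $k$, some step crosses $k$. In particular $Z_0\subset Z_1\subset\dots\subset Z_\ell$.

For a set $\sigma$ with runs of lengths $t_1,t_2,\dots$, put $c(\sigma)=\sum_i\lceil t_i/2\rceil\le|\sigma|$. Extending each odd run to the right gives a union of $c(\sigma)$ disjoint dominoes. So $\sigma\in Z_{\ell-1}$ whenever $c(\sigma)<\ell$.

\noindent(b) Here $c(\sigma)\ge\ell$. A domino meets at most one run of $\sigma$. Hence in any facet containing $\sigma$, the $i$-th run is covered by exactly $\lceil t_i/2\rceil$ dominoes, and there are no other dominoes. Their position is unique if $t_i$ is even, and is determined up to a shift by one if $t_i$ is odd. So the level varies by at most $\ell$.

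\noindent(c) Let $\Pi$ be the set of real trigonometric polynomials of degree at most $\ell$, with constant term $1$, that are nonnegative at the points $2\pi x/M$. This is the polar of the cyclic polytope on the trigonometric moment curve, so it is a simple polytope with dual complex $Z_\ell$. The vertex corresponding to $F$ is a positive multiple of
\[
\prod_{i=1}^{\ell}\Big(\cos\frac{\pi}{M}-\cos\Big(t-\frac{(2x_i+1)\pi}{M}\Big)\Big).
\]
Multiplying the coefficient of $e^{-\mathrm i\ell t}$ by a suitable constant, we get a linear map $z\colon\Pi\to\mathbb C$ whose value at this vertex is nonzero and has argument $2\pi(\theta(F)-k+\frac14)/M$.

No vertex has $z$ real. So $\Pi'=\Pi\cap z^{-1}(\mathbb R)$ is a simple polytope, whose vertices lie on edges of $\Pi$ and thus correspond to ridges of $Z_\ell$. By~\eqref{eq:step}, no edge of $\Pi$ meets $z^{-1}(0)$. The vertices of $\Pi'$ with $z>0$ are the ridges that cross $k$, and those with $z<0$ are the ridges that cross $k'=k+\lceil M/2\rceil$. Hence the dual complex of $\Pi'$ is the sphere $P_k\cup P_{k'}$. Ordering by a small perturbation of $-z$ gives a shelling of it that begins with $P_k$. So $P_k$ is a shellable ball, and its boundary is $P_k\cap P_{k'}=Z_{\ell-1}$.
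\end{proof}

\begin{lemma}\label{lem:sweep}
The pair $(Q[k,k'),P_k)$ is shelled by increasing level, and the pair $(Q[k,k'),P_{k'})$ is shelled by decreasing level.
\end{lemma}
\begin{proof}
Let $R$ be the set of right vertices of a facet $F$ of the sector. Deleting an element of $R$ gives a ridge whose other facet has lower level. This ridge lies in an earlier facet or in $P_k$. On the other hand, $R$ consists of $\ell$ runs of length one. Every other facet containing $R$ is obtained from $F$ by shifting some dominoes to the right, so its level is one of $\theta(F)+1,\dots,\theta(F)+\ell$. Hence $R$ lies neither in an earlier facet nor in $P_k$. The second claim is symmetric.
\end{proof}

It is less evident that a sector can be shelled without starting from a page.

\begin{lemma}\label{lem:thin}
Every sector $Q[k,k')$ is a shellable ball with boundary $P_k\cup P_{k'}$.
\end{lemma}
\begin{proof}
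It suffices to shell $Q=Q[k,k+\ell)$. Indeed $Q$ contains $P_k$, so the remaining facets can be appended by Lemma~\ref{lem:sweep}, and Proposition~\ref{prop:facts}(b) applies.

Regard $k$ as an integer. Lift the left vertices of a facet $F$ of $Q$ to an increasing sequence $(x_i)_{i\in\Z}$ of integers with $x_{i+\ell}=x_i+M$. There is a unique way to index it so that
\[
e=x_1+\dots+x_\ell-k\quad\text{satisfies}\quad 0\le e\le\ell-1 .
\]
The \emph{gaps} $g_i=x_{i+1}-x_i-2$ are nonnegative and $\ell$-periodic, and their sum over a period is $L=M-2\ell$. Translating all $x_i$ by one changes their sum by $\ell$. So every such sequence of gaps occurs for exactly one facet of $Q$.

Let $j\in\{0,\dots,\ell-1\}$ be the least number with $g_{-j}>0$. Put $y_i=x_{i-j}$, and call $\{y_i,y_i+1\}$ the $i$-th domino, for $1\le i\le\ell$. Thus there is a positive gap before the first domino and after the last, and the gaps between the first $j+1$ dominoes are zero. Order the facets by decreasing $j$, and for equal $j$ by increasing
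\[
\Phi=\frac{e^2}{2}-\sum_{i=1}^{\ell}(i-1)\,y_i ,
\]
breaking ties arbitrarily. Let $D(F)$ be the set of $v\in F$ such that $F-v$ lies in an earlier facet. We compute this set.

Deleting $y_i+1$ shifts the dominoes $i-t+1,\dots,i$ to the left, for some $1\le t\le i$. The resulting facet lies in $Q$ if and only if $e\ge t$. If it does and $i\le j$, then $j$ decreases, so it comes later. Let $i>j$. Then $j$ cannot decrease, and it can increase only if $t=i$. If $j$ stays the same, then $\Phi$ changes by $t(i-e-\frac12)$. In both cases we get an earlier facet of $Q$ if and only if $i\le e$.

Deleting $y_i$ shifts the dominoes $i,\dots,i+t-1$ to the right, for some $1\le t\le\ell-i+1$. The resulting facet lies in $Q$ if and only if $e+t\le\ell-1$. If it does and $2\le i\le j+1$, then $j$ decreases. For the other values of $i$, the number $j$ cannot decrease, and it can increase only if $t=\ell-i+1$. If $j$ stays the same, then $\Phi$ changes by $t(e-i+\frac32)$. In both cases we get an earlier facet of $Q$ if and only if $i\ge e+2$. Therefore
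\[
D(F)=\{y_i+1:\ j<i\le e\}\ \cup\ \{y_i:\ \max(j,e)+2\le i\le\ell\},\qquad |D(F)|=\ell-1-j .
\]
Counting sequences of gaps, we find $\binom{L-1+c}{c}$ facets with $|D(F)|=c$, for $0\le c\le\ell-1$.

Now fix $t\le\ell-1$ and count the pairs $(F,\sigma)$ with $D(F)\subseteq\sigma\subseteq F$ and $|\sigma|=t$. Their number is the coefficient of $T^t$ in
\[
\sum_{c\ge0}\binom{L-1+c}{c}T^c(1+T)^{2\ell-c}=(1+T)^{2\ell}\Big(1-\frac{T}{1+T}\Big)^{-L}=(1+T)^M ,
\]
namely $\binom Mt$. By Lemma~\ref{lem:pages}(a), each of the $\binom Mt$ sets $\sigma$ of size $t$ is a face of $Q$, and it forms such a pair with the first facet containing it. So there are no other pairs. Applying this to the pair $(F,D(F))$, we see that $D(F)$ lies in no facet earlier than $F$. Hence the order is a shelling with restriction faces $D(F)$.
\end{proof}

Now let $M=rm$, with $r\ge5$ and $m\ge\ell$. Let $\Gamma$ be the cycle with vertices $0,\dots,r-1$, taken modulo $r$. To each face $\rho$ of $\Gamma$ we attach a subcomplex $Z^\rho$ of $Z_\ell$:
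\[
Z^{\varnothing}=Z_{\ell-1},\qquad Z^{\{i\}}=P_{im},\qquad Z^{\{i,i+1\}}=Q[im,(i+1)m).
\]
The next theorem, together with~\eqref{eq:step}, contains Main Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:book}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item The facets of $Z^\rho$ have $2\ell-2+|\rho|$ vertices. If $\rho\neq\varnothing$, then $Z^\rho$ is a ball with boundary $\bigcup_{\rho'\subsetneq\rho}Z^{\rho'}$.
\item Every $\sigma\in Z_\ell$ has a \emph{carrier} $\kappa(\sigma)\in\Gamma$, such that $\sigma\in Z^\rho$ if and only if $\kappa(\sigma)\subseteq\rho$.
\item For all faces $\rho'\subseteq\rho$ of $\Gamma$, the pair $\big(Z^\rho,\ \{\sigma\in Z^\rho:\rho'\not\subseteq\kappa(\sigma)\}\big)$ is shellable.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) follows from Lemmas~\ref{lem:pages}(c) and~\ref{lem:thin}.

(b) A face of $Z_{\ell-1}$ lies in every $Z^\rho$. By Lemma~\ref{lem:pages}(b), any other face of $P_{im}$ lies only in that page and in the two adjacent sectors. If $\sigma$ lies in no page $P_{im}$, then it lies in a single sector, because the facets containing $\sigma$ are connected through ridges containing $\sigma$.

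(c) For $\rho'=\varnothing$ the claim is that $Z^\rho$ is shellable, which we know. For $\rho'=\rho\ne\varnothing$ the pair is $(Z^\rho,\partial Z^\rho)$, and Proposition~\ref{prop:facts}(c) applies. If $\rho'$ is one vertex of an edge $\rho$, use Lemma~\ref{lem:sweep}.
\end{proof}

\section{Proof of Main Theorem B}\label{sec:B}

We first build a $3$-dimensional pattern $W$. Then we substitute pages and sectors for some of its vertices and edges, and finally we glue many such complexes in a row.

\subsection*{The pattern}
Fix $s\ge6$. Let $J$ be the join of two cycles $a_0\cdots a_{2s+1}$ and $b_0\cdots b_{2s+1}$, with indices modulo $2s+2$. It is a $3$-sphere whose facets
\[
[i,j]=\{a_i,a_{i+1},b_j,b_{j+1}\}
\]
form a toroidal grid. Let $\Gamma_a$ be the shorter cycle $a_0\cdots a_{2s}$, and let $\Gamma_b$ be the cycle $b_0\cdots b_{2s}$. Their closing edges $a_{2s}a_0$ and $b_{2s}b_0$ are not in $J$. Let $\varphi$ be the automorphism of $J$ that sends $a_i$ to $a_{i+s+1}$ and fixes every $b_j$. Consider the staircases
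\[
H^-=[0,0]\cup[1,0]\cup[1,1]\cup[2,1]\cup\dots\cup[2s,2s],\qquad H^+=\varphi(H^-).
\]
In this order each facet of $H^-$ after the first is glued along a triangle and brings one new vertex. So $H^-$ is a shellable ball with all its edges on the boundary. The cycle
\[
\gamma=a_0a_1\cdots a_{2s+1}\,b_{2s+1}\cdots b_1b_0
\]
cuts $\partial H^-$ into two disks $\Delta_1,\Delta_2$. Let $\gamma^-$ be obtained from $\gamma$ by replacing the path $a_0\cdots a_{2s}$ with the edge $a_0a_{2s}$. Let $\gamma^+$ be obtained from $\varphi(\gamma)$ by replacing the path $b_0\cdots b_{2s}$ with the edge $b_0b_{2s}$. With new vertices $u,v,w,v',w'$, put
\begin{align*}
G^-&=(uv*\Gamma_a)\ \cup\ (vw*\gamma^-)\ \cup\ (v*\Delta_1)\ \cup\ (w*\Delta_2),\\
G^+&=(v'*\varphi(\Delta_1))\ \cup\ (w'*\varphi(\Delta_2))\ \cup\ (v'w'*\gamma^+).
\end{align*}
Let $W$ be generated by $G^-$, $G^+$, and the facets of $J$ outside $H^-\cup H^+$. Its \emph{bottom} and \emph{top} are the bipyramids
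\[
\Sigma^-=(u*\Gamma_a)\cup(w*\Gamma_a),\qquad \Sigma^+=(v'*\Gamma_b)\cup(w'*\Gamma_b).
\]

\begin{lemma}\label{lem:pattern}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $\Gamma_a$, $\Gamma_b$ and $\Sigma^-$ are induced subcomplexes of $W$.
\item Each triangle of $\Sigma^\pm$ lies in exactly one tetrahedron of $W$, which belongs to $G^\pm$. Every other triangle of $W$ lies in exactly two.
\item The pair $(W,\Sigma^-)$ is shellable.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is read off from the list of facets; note that $uw$ is not an edge. The same list shows that a triangle of $G^\pm$ lies in one tetrahedron of $G^\pm$ if it belongs to $\partial H^\pm\cup\Sigma^\pm$, and in two otherwise. This gives (b).

For (c), we first find a shelling of $J$ that begins with $H^-$ and ends with $H^+$. Let $U\supset H^-$ be generated by the facets $[i,j]$ with
\[
0\le j\le2s,\qquad \lfloor j/2\rfloor\le i\le\lfloor j/2\rfloor+s .
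\]
After $H^-$, add the other facets of $U$ by increasing $|i-j-\frac12|$. If $i\ge j+2$, then $[i-1,j]$ and $[i,j+1]$ are earlier facets of $U$, and the edge $a_{i+1}b_j$ is new. If $i\le j-1$, then $[i+1,j]$ and $[i,j-1]$ are earlier facets of $U$, and the edge $a_ib_{j+1}$ is new. So $U$ is a shellable ball, with these edges as restriction faces.

Next add the row $j=2s+1$. The facets of $U$ containing $b_0$ are $[0,0],\dots,[s,0]$, and those containing $b_{2s+1}$ are $[s,2s],\dots,[2s,2s]$. So we can add the facets $[i,2s+1]$ in the following order:
\[
\begin{array}{l|cccc}
i & s & s+1,\dots,2s & s-1,\dots,0 & 2s+1\\ \hline
\text{restriction face} & b_0b_{2s+1} & a_{i+1}b_0 & a_ib_{2s+1} & a_0a_{2s+1}
\end{array}
\]
The remaining facets form the ball $\varphi(U)$, which meets the previous ones in its boundary. By Proposition~\ref{prop:facts}(c) we can add them in the reverse of the order used for $U$. This ends with $H^+$.

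Now we shell $(W,\Sigma^-)$. Begin with $uv*\Gamma_a$, following a shelling of $\Gamma_a$; the new faces are those containing $v$. Then go once around $vw*\gamma^-$, starting with the edge $a_0a_{2s}$ and ending with $b_0a_0$. The first restriction face is $vw$, the last is $a_0b_0$, and each of the others is a new vertex. The complexes $v*\Delta_1$ and $w*\Delta_2$ meet what precedes them in $v*\gamma$ and $w*\gamma$, respectively. They can be added by Proposition~\ref{prop:facts}(c),(d). This completes $G^-$.

Since $G^-\cap J=\partial H^-$, we can continue with the facets of $J$ outside $H^-\cup H^+$, in the order found above. Then $\partial H^+$ is present, and we add $v'*\varphi(\Delta_1)$ and $w'*\varphi(\Delta_2)$, following shellings of the two disks. Finally, go once around $v'w'*\gamma^+$, ending with the edge $b_0b_{2s}$. The first restriction face is $v'w'$ and the last is $b_0b_{2s}$. Each of the others consists of $v'$, $w'$ and the newly reached vertex of $\gamma^+$.
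\end{proof}

\subsection*{The substitution}
Let $m\ge\ell\ge1$ and $M=(2s+1)m$. Take two copies $A_\ell$, $B_\ell$ of $Z_\ell$ on disjoint vertex sets, with subcomplexes $A_{\ell-1}$, $B_{\ell-1}$. Theorem~\ref{thm:book}, with $r=2s+1$, gives carrier maps $\kappa\colon A_\ell\to\Gamma_a$ and $\kappa\colon B_\ell\to\Gamma_b$. Let $E$ be a shellable sphere on further vertices, or $E=\{\varnothing\}$.

Call \emph{auxiliary} the seven vertices $a_{2s+1},b_{2s+1},u,v,w,v',w'$. Given faces $\alpha\in A_\ell$, $\beta\in B_\ell$, $\eta\in E$ and a set $\tau$ of auxiliary vertices, define the carrier of $\alpha\cup\beta\cup\eta\cup\tau$ to be $\kappa(\alpha)\cup\kappa(\beta)\cup\tau$. For a subcomplex $X$ of $W$ or of $J$, let $X^\sharp$ consist of all such sets whose carrier is a face of $X$. This is a simplicial complex, because $\kappa$ preserves inclusions. For example,
\begin{equation}\label{eq:ends}
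(\Sigma^-)^\sharp=\partial(uw)*A_\ell*B_{\ell-1}*E,\qquad (\Sigma^+)^\sharp=\partial(v'w')*A_{\ell-1}*B_\ell*E .
\end{equation}
So passing through $W^\sharp$ moves one domino from the first vertex set to the second.

\begin{lemma}\label{lem:subst}
The pair $(W^\sharp,(\Sigma^-)^\sharp)$ is shellable, and its facets have $4\ell+\dim E+1$ vertices. The facets of $(\Sigma^\pm)^\sharp$ lie in exactly one facet of $W^\sharp$, and all other ridges lie in exactly two.
\end{lemma}
\begin{proof}
Write a tetrahedron of $W$ as $F=\rho_a\cup\rho_b\cup\tau$, with $\rho_a\in\Gamma_a$, $\rho_b\in\Gamma_b$ and $\tau$ auxiliary. Then $F^\sharp=Z^{\rho_a}*Z^{\rho_b}*E*\tau$. By Theorem~\ref{thm:book}(a), this is a ball with boundary $(\partial F)^\sharp$, and its facets have the stated size.

Add these balls following the shelling of Lemma~\ref{lem:pattern}(c). If $F$ has restriction face $R$, the new faces of $F^\sharp$ are those whose carrier contains $R$. This imposes a separate condition on each factor of the join. So the new faces can be shelled, by Theorem~\ref{thm:book}(c) and Proposition~\ref{prop:facts}(d).

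By Theorem~\ref{thm:book}(a), the carrier of a ridge is a tetrahedron or a triangle. If it is a tetrahedron $F$, the ridge is interior to $F^\sharp$ and lies in none of the other balls. If it is a triangle, the ridge lies in exactly one facet of $F^\sharp$ for each tetrahedron $F$ containing that triangle. Now apply Lemma~\ref{lem:pattern}(b).
\end{proof}

\begin{lemma}\label{lem:width}
Every path of adjacent facets in $W^\sharp$ from $(G^-)^\sharp$ to $(G^+)^\sharp$ has length at least $(s-5)m/\ell$.
\end{lemma}
\begin{proof}
Passing to a subpath, we may assume that only the first and the last facet lie in $(G^-)^\sharp\cup(G^+)^\sharp$. The first ridge crossed then has its carrier in $\partial H^-$, and the last one has its carrier in $\partial H^+$. Replacing the two end facets, we obtain a path of the same length in $J^\sharp$, from $(H^-)^\sharp$ to $(H^+)^\sharp$.

We attach to each facet of $J^\sharp$ two residues $\xi,\zeta$ modulo $2sm$. If the facet contains $a_{2s+1}$, put $\xi=0$; in this case its part $\alpha$ is a facet of $P_0$ or of $P_{2sm}$. Otherwise $\alpha$ is a facet of $A_\ell$ with level in $\{0,\dots,2sm-1\}$, and we let $\xi$ be that level. Define $\zeta$ in the same way from $b_{2s+1}$ and $\beta$. Let $\delta$ be the cyclic distance between $\xi$ and $\zeta$.

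One step of the path changes at most one of $\xi,\zeta$, and changes it by at most $\ell$. This follows from~\eqref{eq:step}. For a step that gains or loses $a_{2s+1}$ or $b_{2s+1}$, note that a facet of $Z_\ell$ with a ridge in $P_0$ or $P_{2sm}$ has level within $\ell$ of $0$ or $2sm$. So each step changes $\delta$ by at most $\ell$.

A facet of $(H^-)^\sharp$ has carrier $[i,j]$ with $0\le i,j\le2s$ and $i-j\in\{0,1\}$. Then $\xi$ and $\zeta$ have representatives in $[im,(i+1)m]$ and $[jm,(j+1)m]$, so $\delta\le2m$.

A facet of $(H^+)^\sharp$ has carrier $[i,j]$ for integers $0\le j\le2s$ and $i\le3s+1$ with $i-j\in\{s+1,s+2\}$. The two columns through $a_{2s+1}$ contribute nothing to $\xi$, so now $\xi$ has a representative in $[(i-2)m,(i+1)m]$. Hence $\xi-\zeta$ has a representative in $[(s-2)m,(s+3)m]$, and $\delta\ge(s-3)m$.

Thus $\delta$ increases by at least $(s-5)m$ along the path.
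\end{proof}

\subsection*{The gluing}

\begin{theorem}\label{thm:sphere}
Let $s\ge6$, $m\ge K\ge1$ and $N\ge1$. There is a shellable sphere of dimension $K^2+K+1$, with
\[
(K+N)(2s+1)m+5KN+4
\]
vertices, whose diameter is at least $N(s-5)m\,h_K$.
\end{theorem}
\begin{proof}
Let $V_1,\dots,V_{K+N}$ be disjoint copies of $\Z/M\Z$, where $M=(2s+1)m$. For a vector $\lambda=(\lambda_1,\dots,\lambda_{K+N})$ of \emph{loads} $0\le\lambda_i\le K$, let $Z(\lambda)$ be the join of the spheres $Z_{\lambda_i}$ on the sets $V_i$. Start from
\[
\lambda^0=(1,2,\dots,K,0,\dots,0).
\]
We change the loads in rounds $q=0,\dots,N-1$. Each round consists of moves $\ell=1,\dots,K$. Move $\ell$ of round $q$ lowers the load of $V_{q+\ell}$ from $\ell$ to $\ell-1$, and raises the load of $V_{q+K+1}$ from $\ell-1$ to $\ell$. So each round shifts the sequence $1,2,\dots,K$ one place to the right. Let $\lambda^t$ be the vector after $t$ moves. The total load is always $K(K+1)/2$, and
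\begin{equation}\label{eq:record}
\text{whenever a load is raised, its new value exceeds all its earlier values.}
\end{equation}

For the $t$-th move, say move $\ell$ of round $q$, take a copy $W_t$ of $W^\sharp$. We put $A_\ell$ on $V_{q+\ell}$ and $B_\ell$ on $V_{q+K+1}$, and we let $E$ be the join of the other factors of $Z(\lambda^t)$. For $t>1$, the vertices $u,w$ of $W_t$ are the vertices $v',w'$ of $W_{t-1}$. All other auxiliary vertices are new. Every facet of $W_t$ has
\[
4\ell+K(K+1)-2(2\ell-1)=K^2+K+2
\]
vertices. By~\eqref{eq:ends}, the top of $W_t$ is a suspension $\Sigma_t$ of $Z(\lambda^t)$, and it coincides with the bottom of $W_{t+1}$. Let $\Sigma_0$ be the bottom of $W_1$. Let $W_0$ and $W_{KN+1}$ be cones, with new apices, over the shellable spheres $\Sigma_0$ and $\Sigma_{KN}$. Put
\[
S=W_0\cup W_1\cup\dots\cup W_{KN+1}.
\]

We claim that $W_t\cap(W_0\cup\dots\cup W_{t-1})=\Sigma_{t-1}$ for all $t\ge1$. This is clear for the last cone. Otherwise let $\alpha\cup\beta\cup\eta\cup\tau$ be a face of $W_t$ that lies in an earlier piece. Then $\tau\subseteq\{u,w\}$, and $\beta\in B_{\ell-1}$ by~\eqref{eq:record}. So all vertices of its carrier lie in $\Sigma^-$, and the claim follows from Lemma~\ref{lem:pattern}(a).

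By the claim, a shelling of $W_0$, the shellings of Lemma~\ref{lem:subst}, and a shelling of the last cone relative to its base concatenate to a shelling of $S$. Also by the claim, a ridge that lies in more than one piece is a facet of some $\Sigma_t$. It then contains a suspension vertex of $\Sigma_t$, so it lies only in $W_t$ and $W_{t+1}$. Hence every ridge of $S$ lies in exactly two facets, by Lemma~\ref{lem:subst}. So $S$ is a PL sphere by Proposition~\ref{prop:facts}(b).

It also follows that a path of adjacent facets can change pieces only by crossing a facet of some $\Sigma_t$. So a path from $W_0$ to $W_{KN+1}$ contains, for each $1\le t\le KN$, a subpath that runs inside $W_t$ from its bottom to its top. These subpaths are disjoint. By Lemmas~\ref{lem:pattern}(b) and~\ref{lem:width}, their total length is at least
\[
N\sum_{\ell=1}^{K}\frac{(s-5)m}{\ell}=N(s-5)m\,h_K .
\]
Finally, the vertices of $S$ are those of the sets $V_i$, five new auxiliary vertices per move, the two suspension vertices of $\Sigma_0$, and the two apices.
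\end{proof}

Taking $s=10$ and $m=N=K$, we get $n=47K^2+4$ vertices and diameter at least $5K^2h_K>5K^2\ln K$. Since $\frac1{20}\,n\ln n=(4.7+o(1))K^2\ln K$, this proves Main Theorem~\ref{thm:B}.

\section{Proof of Main Theorem C}\label{sec:C}

Let $d\ge3$, and choose $K\ge1$ with $K^2+K+1\le d\le K^2+3K+2$. We have $h_K>\ln(K+\frac32)$: this holds for $K=1$, and the left side increases faster than the right. Since $d<(K+\frac32)^2$, it follows that $\frac12h_K>\frac14\ln d$. So we can fix $s$, and then $m\ge K$, so large that
\[
c=\frac{(s-5)m\,h_K}{(2s+1)m+5K}\ >\ \frac14\ln d .
\]
As $N$ varies, the vertex numbers of the spheres in Theorem~\ref{thm:sphere} form an arithmetic progression, and the sphere with $n$ vertices has diameter at least $cn-O(1)$.

We reach dimension $d$ by a bounded number of suspensions. We then reach any prescribed large number of vertices by a bounded number of stackings, each of which replaces the last facet of a shelling by the cone over its boundary. Both operations preserve shellability. Neither decreases the diameter, because the old dual graph is obtained from the new one by contracting edges. So for all large $n$ there is a shellable $d$-sphere with $n$ vertices and diameter at least $cn-O(1)\ge\frac14\,n\ln d$. \qed

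\begin{remark}
By the theorem of Provan and Billera, these spheres are not vertex-decomposable once $\frac14\ln d\ge1$. Thus the first step of the hierarchy, from vertex-decomposable to shellable, already changes the order of growth of the diameter.
\end{remark}

\end{document}
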